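\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ah}{\mathcal{A}}
\newcommand{\Mh}{\mathcal{M}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Rh}{\mathcal{R}}
\newcommand{\Vh}{\mathcal{V}}
\newcommand{\hSh}{\hat{\mathcal S}}
\newcommand{\hHh}{\hat{\mathcal H}}
\newcommand{\hEt}{\hat{\mathrm{Et}}\,}
\newcommand{\hT}{\hat{\mathrm{T}}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\RG}{R\Gamma}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Comp}{\mathrm{Comp}}
\newcommand{\Spa}{\mathrm{Spa}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\colim}{\operatorname*{colim}}
\newcommand{\oX}{\overline{X}}
\newcommand{\oY}{\overline{Y}}
\newcommand{\oZ}{\overline{Z}}

\newtheorem{theorem}{Theorem}[section]
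\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{cor}[theorem]{Corollary}

\begin{document}
\title{Finiteness of Profinite Tame Homotopy Types}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the profinite tame homotopy type of every separated scheme of finite type over an algebraically closed field of characteristic $p$ is a homotopy retract of a finite profinite cell complex. Resolution of singularities is not assumed. For a proper scheme this is a statement about the full profinite \'etale homotopy type. In particular, tame fundamental groups are finitely presented, and tame cohomology with finite coefficients is finite, $p$-torsion coefficients included. We also determine when the retract is itself a finite complex.
\end{abstract}
\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$. By a variety we mean a separated $k$-scheme of finite type. A complex variety has the homotopy type of a finite cell complex, and this accounts for all the basic finiteness properties of its topology. Over $k$ the substitute for the underlying space is the \'etale homotopy type of Artin and Mazur \cite{AM}. Quick \cite{Q} realized its profinite completion as an object $\hEt X$ of a model category $\hSh$ of profinite spaces, where homotopy groups are profinite and cells can be attached. Grothendieck suggested in \cite{PS} that \'etale homotopy types should resemble finite polyhedra; see \cite{HW} for a recent discussion. The basic question is whether some form of this is true in characteristic $p$.

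Three adjustments are forced. First, an affine variety of positive dimension is a $K(\pi,1)$ for a group that is not finitely generated \cite{Ach}. So one has to exclude wild ramification at infinity. This is achieved by the tame site of H\"ubner and Schmidt \cite{HS}. We write $\hT X$ for its profinite homotopy type, which agrees with $\hEt X$ when $X$ is proper. Second, attaching maps must be allowed to be profinite: an example of Hu and Zhang shows that even the $\ell$-adic homotopy type of a smooth projective variety need not be the completion of a finite CW complex, see \cite{HW}. Third, one has to allow retracts, since already for $\Pro^1$ the Euler characteristics with coefficients in $\Fp$ and in $\F_\ell$ differ.

Partial results are known. Esnault, Shusterman and Srinivas \cite{ESS} proved that the tame fundamental group is finitely presented if $X$ is the complement of a normal crossings divisor in a smooth projective variety, and they explain why their method needs this compactification. Lara, Srinivas and Stix \cite{LSS} treated proper schemes. The finite presentation results of Achinger, H\"ubner, Lara and Stix \cite{AHLS} again depend on good compactifications. In higher degrees, finiteness has been studied one prime at a time and for trivial or finite fundamental group \cite{HZ,DHZ,HW}. For tame cohomology with $p$-torsion coefficients, the results of \cite{Hub} and \cite{HS} on smooth varieties of arbitrary dimension assume resolution of singularities.

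We show that after these three adjustments the answer is positive without any further hypothesis. \emph{For every variety $X$ over $k$, the profinite space $\hT X$ is a homotopy retract of a profinite complex with finitely many cells, of dimension at most $\max(2\dim X,2)$.} This is Theorem \ref{main}. It implies that the tame fundamental group of every connected variety is finitely presented, and that the tame cohomology of every variety with finite local coefficients is finite. It also implies that the profinite \'etale homotopy type of every proper variety is finitely dominated. The only obstruction to being a finite complex is the variation of the Euler characteristic with the coefficients.

We begin with the homotopy theory. In Section 2 we characterize finitely dominated profinite spaces by a bound on cohomology that is linear in the rank of the coefficients. This combines Wall's construction \cite{Wall} with Lubotzky's criterion for finite presentation \cite{Lub}, which was brought into algebraic geometry in \cite{ESS}. In Section 3 we prove this bound for $\hT X$. For coefficients prime to $p$ the argument is a familiar one; compare \cite{ESS,Org,HT}. The difficulty lies at $p$, where tame cohomology is a colimit over all compactifications and does not satisfy descent along alterations.

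Two observations overcome it. By fibring in projective lines, we show that blowing up a normal crossings boundary creates no $\Fp$-cohomology in the limit. By Smith theory, this property passes to quotients by arbitrary finite groups, and so do linear bounds. Hence the quotients provided by de Jong's Galois alterations \cite{dJ} can take the place of resolutions. Such quotients were used in a similar role by Chatzistamatiou and R\"ulling \cite{CR} for Witt vector cohomology modulo torsion. Here it is the torsion that we have to control.

\section{Finiteness Conditions for Profinite Spaces}

Let $\hSh$ be the model category of profinite spaces of \cite{Q} and let $\hHh$ be its homotopy category. A map is a weak equivalence if it induces isomorphisms on $\pi_0$, on profinite fundamental groups, and on cohomology with finite abelian local coefficients. A space is called $\pi$-finite if it has finitely many components and finitely many nonzero homotopy groups, all finite. By \cite{BHH}, the $\infty$-category underlying $\hSh$ is the category of pro-objects of $\pi$-finite spaces. All limits, pushouts and fibres in this section are formed there.

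We use the following standard facts, see \cite[Appendix E]{Lur}. Every map is a cofiltering limit of maps of $\pi$-finite spaces. Homotopy groups, including $\pi_0$, commute with these limits and detect weak equivalences. Cohomology with finite local coefficients takes these limits to colimits. The group $\pi_nX$ is the set of pointed homotopy classes of maps from the completed sphere $\hat S^n$ to $X$. Finally, a cofiltering homotopy limit of nonempty $\pi$-finite spaces is nonempty.

\subsection{Profinite cell complexes}

\begin{defn}
To {\rm attach an $n$-cell} to a profinite space $K$ is to form the pushout of $\hat D^n\leftarrow \hat S^{n-1}\to K$. A {\rm finite profinite complex} of dimension $\le n$ is a profinite space obtained from the empty space by attaching finitely many cells of dimension $\le n$. A profinite space is {\rm finitely dominated} if it is a retract in $\hHh$ of a finite profinite complex.
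\end{defn}

Mapping into $\pi$-finite spaces turns pushouts into pullbacks. Hence the van Kampen theorem and excision hold for cell attachments.

By a \emph{coefficient system} we mean a local system $M$ of vector spaces of constant finite dimension $\rk M$ over a prime field $\F_\ell$. Here $\ell$ may be any prime. We write $h^i$ for the dimension of $H^i$ and $\chi=\sum(-1)^ih^i$. If $K$ is a finite profinite complex with $c_i$ cells of dimension $i$, then excision gives
\begin{equation}\label{cells}
h^i(K;M)\le c_i\rk M,\qquad \chi(K;M)=\rk M\cdot\sum_i(-1)^ic_i .
\end{equation}

\subsection{Relative homotopy groups}
A map $f:K\to X$ of connected pointed profinite spaces is $n$-connected if it is bijective on $\pi_i$ for $i<n$ and surjective on $\pi_n$. We write $\pi_n(f)$ for $\pi_{n-1}$ of its fibre.

\begin{lemma}\label{hurewicz}
Let $n\ge2$ and let $f:K\to X$ be an $(n-1)$-connected map which induces an isomorphism on the fundamental group $\pi$. Then $f$ is a cofiltering limit of $(n-1)$-connected maps of $\pi$-finite spaces. The group $\pi_n(f)$ is a profinite $\pi$-module. For every finite $\pi$-module $M$ we have $H^i(X,K;M)=0$ for $i<n$, and evaluation is an isomorphism from $H^n(X,K;M)$ to the group $\Hom_\pi(\pi_n(f),M)$ of continuous equivariant homomorphisms.
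\end{lemma}
\begin{proof}
Write $f$ as a limit of maps $K_\alpha\to X_\alpha$ of connected pointed $\pi$-finite spaces. Let $K_\alpha\to X'_\alpha\to X_\alpha$ be the Moore--Postnikov factorization in which the first map is $(n-1)$-connected and the second is injective on $\pi_{n-1}$ and bijective on the higher homotopy groups. Since cofiltering limits of finite groups are exact, $\lim X'_\alpha\to X$ is bijective on all homotopy groups. This proves the first assertion.

The fibre $F_\alpha$ of $K_\alpha\to X'_\alpha$ is $(n-2)$-connected. The Serre spectral sequence shows that the relative cohomology vanishes below degree $n$ and equals $\Hom_{\pi_1K_\alpha}(\pi_{n-1}F_\alpha,M)$ in degree $n$. Now pass to the colimit. For $n=2$ the group $\pi_2(f)$ is abelian because it is the cokernel of $\pi_2K\to\pi_2X$.
\end{proof}

\begin{lemma}\label{generators}
Let $N$ be a profinite module over a profinite group $\pi$ and let $r\geq 0$ be an integer. If $\dim\Hom_\pi(N,M)\le r\cdot\rk M$ for every simple finite $\pi$-module $M$, then $N$ is topologically generated by $r$ elements as a module.
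\end{lemma}
\begin{proof}
By compactness we may assume that $N$ is finite. By Nakayama's lemma we may assume that $N=\bigoplus M^{m(M)}$ is semisimple, and it suffices to treat each isotypic component. The hypothesis says that $m(M)\le r\dim_{\End(M)}M$. By the density theorem this is the condition for $M^{m(M)}$ to be generated by $r$ elements.
\end{proof}

\subsection{The finiteness criterion}
Lubotzky \cite[Theorem 0.3]{Lub} proved that a finitely generated profinite group $\pi$ is finitely presented if and only if there is a constant $C$ with $h^2(\pi;M)\le C\rk M$ for all coefficient systems $M$. We extend this to spaces.

\begin{theorem}\label{criterion}
Let $X$ be a connected pointed profinite space and let $m\ge 2$. Then $X$ is a retract in $\hHh$ of a finite profinite complex of dimension $\le m$ if and only if the following conditions hold.
\begin{enumerate}
\item The group $\pi=\pi_1X$ is finitely generated.
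\item There is a constant $C$ with $h^i(X;M)\le C\rk M$ for all $i$ and all coefficient systems $M$.
\item $H^i(X;M)=0$ for all $i>m$ and all coefficient systems $M$.
\end{enumerate}
In this case $\pi$ is finitely presented. Moreover, $X$ is then weakly equivalent to a finite profinite complex if and only if $\chi(X;M)/\rk M$ has the same value for all nonzero coefficient systems $M$.
\end{theorem}
\begin{proof}
The necessity of (1)--(3), and of the condition on $\chi$, follows from the van Kampen theorem and (\ref{cells}).

Assume (1)--(3). Since $H^2(\pi;M)$ injects into $H^2(X;M)$, Lubotzky's theorem shows that $\pi$ is finitely presented. A finite presentation gives a finite profinite complex $K_1$ of dimension $\le2$ and a map $f_1:K_1\to X$ which is an isomorphism on $\pi_1$.

Let $n\geq2$. Suppose that $f_{n-1}:K_{n-1}\to X$ is $(n-1)$-connected and an isomorphism on $\pi_1$, with $K_{n-1}$ finite. By Lemma \ref{hurewicz},
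$$\dim\Hom_\pi(\pi_n(f_{n-1}),M)=h^n(X,K_{n-1};M)\le h^n(X;M)+h^{n-1}(K_{n-1};M).$$
By (2) and (\ref{cells}) this is at most $r\cdot\rk M$ for some integer $r$ independent of $M$. By Lemma \ref{generators} the module $\pi_n(f_{n-1})$ has $r$ generators. Attaching $n$-cells along them gives $f_n:K_n\to X$, which is still an isomorphism on $\pi_1$. There is an exact sequence
\begin{equation}\label{triple}
0\to H^n(X,K_n;M)\to H^n(X,K_{n-1};M)\stackrel{\mathrm{ev}}{\longrightarrow} M^r\to H^{n+1}(X,K_n;M),
\end{equation}
where $\mathrm{ev}$ is evaluation on the generators and hence injective. Thus $H^i(X,K_n;M)=0$ for $i\le n$. A nonzero profinite module has a simple quotient, so Lemma \ref{hurewicz} shows successively that $\pi_i(f_n)=0$ for $2\le i\le n$. Hence $f_n$ is $n$-connected.

We claim that $f_m$ has a section. Write it as a limit of $m$-connected maps $K_\alpha\to X_\alpha$ of $\pi$-finite spaces. Let $L_\alpha$ be the space of lifts of $X\to X_\alpha$ to $K_\alpha$. The Moore--Postnikov tower of $K_\alpha\to X_\alpha$ is finite. The obstructions to lifting lie in groups $H^{i+1}(X;N_i)$ with $i\ge m$ and $N_i$ finite, and these vanish by (3). So $L_\alpha$ is nonempty. By (2) all cohomology groups of $X$ with finite coefficients are finite, so the same tower shows that $L_\alpha$ is $\pi$-finite. The space of sections of $f_m$ is the homotopy limit of the $L_\alpha$ and is therefore nonempty.

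Finally, suppose that $\chi(X;M)/\rk M$ is constant. It is an integer, as one sees by taking $M$ of rank one. Put $n=m+1$. The cohomology of $(X,K_m)$ is concentrated in degree $n$. By (\ref{cells}) its dimension is exactly $r\cdot\rk M$ for an integer $r$ independent of $M$. If we use this $r$ in the construction of $K_n$, then $\mathrm{ev}$ in (\ref{triple}) is bijective. Hence all cohomology groups of $(X,K_n)$ vanish, and $f_n$ is a weak equivalence.
\end{proof}

\section{Applications in tame homotopy theory}

\subsection{The profinite tame homotopy type}
We recall the tame site of a variety $X$ from \cite{HS}. Its objects are the \'etale $X$-schemes. A family $(U_i\to U)$ is a covering if, for every point $u\in U$ and every valuation $v$ of $k(u)$ trivial on $k$, there are a point $u_i$ of some $U_i$ over $u$ and a tamely ramified prolongation of $v$ to $k(u_i)$. The site does not change under universal homeomorphisms. We write $H^*_t$, $h^i_t$ and $\RG_t$ for its cohomology.

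A finite \'etale cover of $X$ is \emph{tame} if it is tamely ramified at all such pairs $(u,v)$. Tameness is stable under base change. The tame covers are the finite locally constant sheaves on the tame site. They are classified by the curve-tame fundamental group $\pi_1^t(X)$ of \cite{KS}, see \cite{HS}. This is the group considered in \cite{ESS}.

\begin{defn}
The {\rm profinite tame homotopy type} $\hT X\in\hHh$ of a variety $X$ is the profinite completion of the shape of its tame topos. We put $\pi_n^t(X)=\pi_n(\hT X)$.
\end{defn}

By the general properties of the shape \cite{Hoy}, the fundamental group of $\hT X$ is the group $\pi_1^t(X)$ above, and its cohomology with finite local coefficients is tame cohomology. We call the coefficient systems on $\hT X$ \emph{tame}. If $M$ is such a system over $\F_\ell$ with $\ell\neq p$, then by \cite[\S 8]{HS}
\begin{equation}\label{ell}
H_t^*(X;M)\cong H^*_{\et}(X;M).
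\end{equation}
If $M$ is a tame system over $\Fp$ and $Y\to X$ is a tame torsor under a finite group $\Delta$ which trivializes $M$, then
\begin{equation}\label{hs}
\RG_t(X,M)=\RG\big(\Delta,\RG_t(Y,\Fp)\otimes M\big).
\end{equation}
Cohomology without a subscript is \'etale cohomology. We work in derived $\infty$-categories, so that colimits and group actions on complexes make sense. We use freely the proper base change theorem, and the fact that a proper scheme of dimension $d$ over a separably closed field of characteristic $p$ has $p$-cohomological dimension at most $d$ \cite[X 5.2]{SGA4}.

For a morphism of varieties $X\to S$, let $\Comp(X/S)$ be the category of proper morphisms $\bar f:\oX\to S$ containing $X$ as a schematically dense open $S$-subscheme. It is nonempty by Nagata's theorem, and it is cofiltering. We put
$$\Rh(X/S)=\colim_{\oX\in\Comp(X/S)}R\bar f_*\Fp .$$
This is a complex of \'etale sheaves on $S$, contravariant in $X$. Its stalk at a geometric point $s$ is $\colim\RG(\oX_s,\Fp)$. If $S$ is proper, then $\Rh(X/k)=\RG(S,\Rh(X/S))$.

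The following description is a combination of published results, none of which uses resolution of singularities.

\begin{prop}\label{comparison}
There is an isomorphism $\Rh(Y/k)\cong\RG_t(Y,\Fp)$, functorial in the variety $Y$. In particular, $H_t^i(Y;\Fp)=0$ for $i>\dim Y$.
\end{prop}
\begin{proof}
By the comparison theorem of \cite[\S 14]{HS}, the tame cohomology of a scheme of pure characteristic agrees with the cohomology of the tame site of the associated adic space, here $\Spa(Y,k)$. By \cite{Hub}, the Artin--Schreier sequence $0\to\Fp\to\Oh^+\to\Oh^+\to0$ is exact on that site, and the tame cohomology of $\Oh^+$ agrees with its cohomology on the topological space $\Spa(Y,k)$.

Let $\lambda:\Spa(Y,k)\to\lim\oY$ be the map to the relative Riemann--Zariski space. By \cite[\S\S 2--3]{Tem}, the preimage of the localization at a point $z$ is the localization of $\Spa(Y,k)$ at a point where the stalk of $\Oh^+$ equals $\Oh_z$. Hence $R\lambda_*\Oh^+=\Oh$, and $\RG(\Spa(Y,k),\Oh^+)=\colim\RG(\oY,\Oh)$. Now take the fibre of Frobenius minus the identity on both sides.
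\end{proof}

If $X$ is proper, then every finite \'etale cover of $X$ is tame by the valuative criterion. So (\ref{ell}), (\ref{hs}) and the proposition show that $\hEt X\to\hT X$ is a weak equivalence.

\subsection{Change of compactification}
We use the flattening theorem \cite[I 5.2.2]{RG} in the following form. Let $X\subset S$ be a schematically dense open subscheme and let $Y\to S$ be a morphism of varieties which is flat over $X$. Then there is a blow-up $S'\to S$ with centre disjoint from $X$ such that the strict transform $Y'$ is flat over $S'$. If $Y\to S$ is an open immersion over $X$, then $Y'\to S'$ is a flat monomorphism and so an open immersion. In particular, these blow-ups are cofinal in $\Comp(X/S)$.

\begin{lemma}\label{etale}
Let $X\subset S$ be schematically dense and open, let $g:S_1\to S$ be an \'etale morphism of varieties, and let $X_1=g^{-1}(X)$. Then $g^*\Rh(X/S)\cong\Rh(X_1/S_1)$.
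\end{lemma}
\begin{proof}
Let $Y\in\Comp(X_1/S_1)$. Flatten $Y\to S$ by a blow-up $S'\to S$ with centre disjoint from $X$. The map $Y'\to S_1\times_SS'$ is proper, flat, and an isomorphism over $X_1$. So it is an isomorphism. Hence the pullbacks of objects of $\Comp(X/S)$ are cofinal in $\Comp(X_1/S_1)$.
\end{proof}

\begin{lemma}\label{blowup}
Let $f:X_1\to X$ be a proper morphism of varieties over $S$ which is an isomorphism outside a closed subscheme $Z\subset X$, and let $Z_1=f^{-1}(Z)$. Then there is an exact triangle
$$\Rh(X/S)\to\Rh(X_1/S)\oplus\Rh(Z/S)\to\Rh(Z_1/S).$$
\end{lemma}
\begin{proof}
A \emph{pair} for $(X,Z)$ consists of $\oX\in\Comp(X/S)$ and a closed subset $W\subset\oX$ with $W\cap X=Z$. A morphism $(\oX',W')\to(\oX,W)$ is a morphism of compactifications sending $W'$ into $W$. The pairs in which $W$ is the closure $\oZ$ of $Z$ are cofinal. These closures are cofinal in $\Comp(Z/S)$, because a blow-up of $\oZ$ with centre disjoint from $Z$ is the strict transform of $\oZ$ in the blow-up of $\oX$ with the same centre. So the fibre of $\Rh(X/S)\to\Rh(Z/S)$ is the colimit, over all pairs, of the direct images with proper support of $\Fp$ on $\oX-W$. The same holds for $(X_1,Z_1)$.

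The maps of pairs $(\oX_1,W_1)\to(\oX,W)$ extending $f$ form a cofiltering category which is cofinal over both categories of pairs. Call such a map \emph{excisive} if $W_1$ is the preimage of $W$ and $\oX_1-W_1\to\oX-W$ is an isomorphism. It suffices to show that the excisive maps are cofinal.

Start with any map of pairs and put $O=\oX_1-W_1$. Since $f$ is proper, the preimage of $X$ in $\oX_1$ is $X_1$. So $O\to\oX$ is an open immersion over $X$, with image $X-Z$. Choose a blow-up $\oX'\to\oX$ with centre disjoint from $X$ such that the strict transform $O'$ of $O$ is open in $\oX'$. Let $\oX_1'$ be the strict transform of $\oX_1$. It also contains $O'$ as an open subscheme. Let $W'$ and $W_1'$ be the complements of $O'$ in $\oX'$ and $\oX_1'$.

The preimage in $\oX_1'$ of $O'\subset\oX'$ contains $O'$ as an open and closed subscheme. It also has the dense subset $X_1-Z_1\subset O'$, so it equals $O'$. Hence $(\oX'_1,W'_1)\to(\oX',W')$ is excisive. Clearly $W_1'$ maps into $W_1$. A point of $\oX'$ over $\oX-W$ lies in the closure of $X-Z$, so it lifts to $\oX_1'$, and any lift lies in $O'$. Hence $W'$ maps into $W$, and the new map of pairs dominates the given one.
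\end{proof}

The case $X_1=\emptyset$ shows that $\Rh(X/S)=\Rh(X_{\mathrm{red}}/S)$.

\subsection{Normal crossings boundaries}
We say that a dense open subscheme $X$ of a reduced variety $S$ is \emph{acyclic in $S$} if $\Fp\to\Rh(X/S)$ is an isomorphism. By Lemma \ref{etale} this condition is \'etale local on $S$. A \emph{modification} is a proper birational morphism of integral varieties.

\begin{lemma}\label{curves}
Let $S$ be a normal integral variety and let $g:Y\to S\times\Pro^1$ be a modification with $Y$ normal. Assume that all fibres of $Y\to S$ have dimension at most one. Then $Rg_*\Fp=\Fp$.
\end{lemma}
\begin{proof}
We may replace $S$ by a strict henselization, with closed point $s$ and function field $K$. The scheme $Y$ remains normal and integral, and its generic fibre is $\Pro^1_K$. Since $\dim Y_s\le1$, the map $g$ has finite fibres over all but finitely many points of $\Pro^1_s$. By Zariski's main theorem it is an isomorphism near some rational point of $\Pro^1_s$. Hence $Y\to S$ has a section.

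A $\Z/p$-torsor on $Y$ is trivial along this section. Its restriction to $\Pro^1_K$ comes from $K$ and is therefore trivial. Since $Y$ is normal, the torsor is trivial. Thus $H^1(Y_s;\Fp)=H^1(Y;\Fp)=0$.

The fibre of $g$ over the generic point of $\Pro^1_s$ is a point. The fibre $F$ over a closed point of $\Pro^1_s$ is a closed subscheme of $Y_s$, and it is connected by Zariski's main theorem. Since $Y_s$ has $p$-cohomological dimension at most one, $H^1(Y_s;\Fp)\to H^1(F;\Fp)$ is surjective. So $\RG(F,\Fp)=\Fp$.
\end{proof}

\begin{prop}\label{product}
Let $Z\to S$ be a morphism of varieties and let $T$ be $\A^1$ or $\Gm$. Then the natural map
$$\mathrm{pr}_S^*\,\Rh(Z/S)\longrightarrow\Rh(Z\times T/S\times\Pro^1)$$
is an isomorphism. In particular, $\Gm^a\times\A^{d-a}$ is acyclic in $(\Pro^1)^d$.
\end{prop}
\begin{proof}
Let $c(Z)$ be the cone of this map. We argue by induction on $\dim Z$, the empty case being trivial. Lemma \ref{blowup} applies to both sides. Together with the induction hypothesis, it allows us to assume that $Z$ is normal and integral, and it shows that $c(Z)\cong c(Z')$ for every modification $Z'\to Z$.

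Fix $\oZ\in\Comp(Z/S)$. For a normal modification $\oZ'\to\oZ$, let $Z'$ be the preimage of $Z$. Then $c(Z)=\colim c(Z')$, where the colimit runs over all $\oZ'$. In this colimit the source of the map becomes the colimit of the direct images of $\Fp$ from $\oZ'\times\Pro^1$ to $S\times\Pro^1$. The target becomes the colimit of the direct images of $\Fp$ from $Y$, taken over all pairs $(\oZ',Y)$ where $Y\to\oZ'\times\Pro^1$ is a normal modification which is an isomorphism over $Z'\times T$.

Given such a pair, flatten $Y\to\oZ'$ by a normal modification $\oZ''\to\oZ'$, and let $Y''$ be the normalization of the strict transform of $Y$. Then $(\oZ'',Y'')$ is again such a pair, and the fibres of $Y''\to\oZ''$ have dimension at most one. So the pairs to which Lemma \ref{curves} applies are cofinal, and $c(Z)=0$.
\end{proof}

Note that this proof modifies $Z$ itself, and not only its boundary. It is Lemma \ref{blowup} that permits this.

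\subsection{Smith theory and quotients}
The next lemma is the classical Smith inequality \cite[Chapter III]{Bre}, adapted to towers of schemes.

Let $Z=(Z_\alpha)$ be a cofiltering system of projective schemes of dimension $\le d$ over an algebraically closed field of characteristic $p$, with compatible actions of a finite group $G$. Let $M$ be a sheaf of $\Fp$-vector spaces on one of the quotients $Z_\alpha/G$. We also write $M$ for its pullbacks. We write $h^i(Z;M)$ and $h^i(Z/G;M)$ for the dimensions, possibly infinite, of the colimits of the cohomology groups.

\begin{lemma}\label{smith}
If a Sylow $p$-subgroup $P$ of $G$ has order $p^m$, then for every $n$
$$\sum_{i\ge n}h^i(Z/G;M)\le(d+1)^m\sum_{i\ge n}h^i(Z;M).$$
\end{lemma}
\begin{proof}
Let $q:Z_\alpha\to Z_\alpha/G$ be the quotient map and let $\Ah=q_*q^*M$. The stalks of $\Ah$ are spaces of functions on orbits. Hence $\Ah^G=M$, and $\Ah^P$ is the direct image of $M$ from $Z_\alpha/P$. Summation over $G/P$ gives a \emph{transfer} $\Ah^P\to\Ah^G$ whose restriction to $\Ah^G$ is multiplication by the unit $[G:P]$. So we may assume $G=P$. By induction along a central series we may then assume that $G=\langle g\rangle$ has order $p$.

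Put $\tau=1-g$ and $\sigma=\tau^{p-1}=1+g+\dots+g^{p-1}$. Let $\iota$ be the inclusion of the image of the fixed locus into $Z_\alpha/G$, and put $\Phi=\iota_*\iota^*\Ah=\iota_*\iota^*M$. One checks on stalks that the sequences
\begin{gather*}
0\to\sigma\Ah\to\Ah\stackrel{(\tau,\mathrm{res})}{\longrightarrow}\tau\Ah\oplus\Phi\to0,\qquad
0\to\tau\Ah\to\Ah\stackrel{(\sigma,\mathrm{res})}{\longrightarrow}\sigma\Ah\oplus\Phi\to0,\\
0\to\sigma\Ah\to M\to\Phi\to0
\end{gather*}
are exact. They are functorial in $\alpha$, so they give long exact sequences of colimits. Put $a_n=\max(h^n(\sigma\Ah),h^n(\tau\Ah))$. The first two sequences give
$$a_n+h^n(\Phi)\le h^n(Z;M)+a_{n+1}.$$
Since $a_n=0$ for $n>d$, the third sequence gives
$$h^n(Z/G;M)\le a_n+h^n(\Phi)\le\sum_{i\ge n}h^i(Z;M).$$
The left side vanishes for $n>d$, and summation proves the lemma.
\end{proof}

\begin{prop}\label{quotient}
Let a finite group $G$ act on a reduced quasi-projective variety $S$, and let $X\subset S$ be a dense $G$-stable open subscheme. If $X$ is acyclic in $S$, then $X/G$ is acyclic in $S/G$.
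\end{prop}
\begin{proof}
The blow-ups $S_\alpha\to S$ in $G$-stable centres disjoint from $X$ are cofinal in $\Comp(X/S)$. Their quotients $S_\alpha/G$ are cofinal among the compactifications of $X/G$ over $S/G$. Indeed, if $T$ is such a compactification, then the closure of $X$ in $T\times_{S/G}S$ is dominated by some $S_\alpha$, and $S_\alpha\to T$ is $G$-invariant.

Let $s$ be a geometric point of $S$ with stabilizer $G_s$, and let $Z_\alpha$ be the fibre of $S_\alpha$ over $s$. Then $Z_\alpha/G_s$ maps by a universal homeomorphism to the fibre of $S_\alpha/G$ over the image of $s$. By hypothesis, $h^0(Z;\Fp)=1$ and $h^i(Z;\Fp)=0$ for $i>0$. Lemma \ref{smith} gives $h^i(Z/G_s;\Fp)=0$ for $i>0$. In degree zero we have $H^0(Z/G_s;\Fp)=H^0(Z;\Fp)^{G_s}=\Fp$.
\end{proof}

We call $X\subset\oX$ a \emph{good compactification} if $\oX$ is smooth and projective and $D=\oX-X$ is a strict normal crossings divisor. We recall Abhyankar's lemma \cite[XIII \S5]{SGA1}. Let $Y\to X$ be a finite \'etale cover which is tamely ramified along $D$, and let $\oY$ be the normalization of $\oX$ in $Y$. Then $\oX$ is covered by affine \'etale neighbourhoods $S$ with \'etale coordinates $t_1,\dots,t_d$, in which $D$ is given by $t_1\cdots t_a=0$, such that $\oY\times_{\oX}S$ is a disjoint union of quotients of
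$$S_e=S[t_1^{1/e},\dots,t_a^{1/e}]$$
by subgroups of $\mu_e^a$. Here $e$ is prime to $p$.

\begin{theorem}\label{acyclic}
Let $X\subset\oX$ be a good compactification, let $Y\to X$ be a tame cover and let $\oY$ be the normalization of $\oX$ in $Y$. Let $G$ be any finite group acting on $\oY$ and preserving $Y$. Then the natural map
$$\RG(\oY/G,\Fp)\longrightarrow\RG_t(Y/G,\Fp)$$
is an isomorphism.
\end{theorem}
\begin{proof}
The scheme $S_e$ is \'etale over $\A^d\subset(\Pro^1)^d$, and the preimage of $X$ in $S_e$ is the preimage of $\Gm^a\times\A^{d-a}$. This preimage is acyclic in $S_e$ by Proposition \ref{product} and Lemma \ref{etale}. By Proposition \ref{quotient} and Lemma \ref{etale}, $Y$ is acyclic in $\oY$. By Proposition \ref{quotient} again, $Y/G$ is acyclic in $\oY/G$. Now apply Proposition \ref{comparison}.
\end{proof}

\subsection{Linear bounds for good compactifications}
In this subsection $j:X\to\oX$ is a good compactification of pure dimension $d$ with boundary $D$. We let $M$ run through the coefficient systems on $X$ that are tamely ramified along $D$, and we put $r=\rk M$. The symbol $O(r)$ denotes a quantity bounded by $Cr$, where $C$ depends neither on $M$ nor on its field of coefficients.

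The methods follow those used in \cite{ESS} in degree two. We write $B$ for a general member of a large multiple of a very ample class. Then $B$ is smooth, $D+B$ is an ample strict normal crossings divisor, and $X\cap B\subset B$ is a good compactification. By Abhyankar's lemma, $M|_{X\cap B}$ is tamely ramified along its boundary.

\begin{prop}\label{goodell}
For $M$ over $\F_\ell$ with $\ell\ne p$, we have $h^i(X;M)=O(r)$. If $X$ is connected, then $\chi(X;M)=r\cdot\chi(X)$ for an integer $\chi(X)$ independent of $\ell$.
\end{prop}
\begin{proof}
The formula for $\chi$ is Deligne's theorem \cite[Corollaire 2.7]{Ill}. The integer $\chi(X)$ is the top Chern number of the logarithmic tangent bundle.

We prove the bound by induction on $d$, the case $d=0$ being clear. The Gysin sequence for $X\cap B\subset X$ allows us to replace $X$ by $X-B$. So we may assume that $X$ is affine and connected, and then $H^i(X;M)=0$ for $i>d$. Choose a new general $B$. The complex $Rj_*M[d]$ is perverse and $\oX-B$ is affine, so $H^i_c(\oX-B;Rj_*M)=0$ for $i<d$. By Abhyankar's lemma, $Rj_*M$ commutes with restriction to $B$. Hence $H^i(X;M)$ injects into $H^i(X\cap B;M)$ for $i<d$, and these groups have dimension $O(r)$. The formula for $\chi$ then bounds $h^d(X;M)$.
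\end{proof}

\begin{prop}\label{goodp}
For $M$ over $\Fp$, we have $h^i(\oX;j_!M)=O(r)$ and $h^i(\oX;j_*M)=O(r)$.
\end{prop}
\begin{proof}
We use induction on $d$ and assume that $\oX$ is connected and $d>0$. The connected open strata of $D$ have good compactifications. By Abhyankar's lemma, $j_*M$ restricts on each of them to a local system of rank $\le r$ which is tamely ramified along the boundary. So it suffices to treat $j_!M$. The decomposition of $X$ into $X-B$ and $X\cap B$ allows us to assume that $D$ is ample.

Let $q:\oY\to\oX$ be the normalization of $\oX$ in a connected Galois cover with group $\Delta$ which trivializes $M$ and is tamely ramified along $D$. Put
$$\Vh(M)=(q_*\Oh_{\oY}\otimes_{\Fp}M)^\Delta .$$
On a neighbourhood $S$ as above, decompose $M\otimes k$ into characters of $\mu_e^a$. This shows that $\Vh(M)$ is locally free of rank $r$, with a basis of elements $t_1^{b_1/e}\cdots t_a^{b_a/e}\otimes v$ where $0\le b_i<e$. In these bases the pairing $\Vh(M)\otimes\Vh(M^\vee)\to\Oh$ is diagonal, and its entries divide $t_1\cdots t_a$. Hence
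\begin{equation}\label{dual}
\Vh(M)^\vee\subset\Vh(M^\vee)(D).
\end{equation}

Write $\Vh=\Vh(M)$. The Frobenius of $\Oh_{\oY}$ induces a $p$-linear endomorphism $\phi$ of $\Vh$ which maps $\Vh(-nD)$ into $\Vh(-pnD)$. The sequence of \'etale sheaves
$$0\to j_!M\to\Vh(-D)\stackrel{\phi-1}{\longrightarrow}\Vh(-D)\to0$$
is exact. On $X$ it is the Artin--Schreier sequence. At a point of $D$ the map $\phi-1$ is bijective on stalks, because $u\mapsto u^p-u$ is bijective on every proper ideal of a henselian local $\Fp$-algebra.

For a $p$-linear endomorphism $\phi$ of a finite-dimensional $k$-vector space $V$, the map $\phi-1$ is surjective. Its kernel has $\Fp$-dimension at most $\dim_kV$, and it is zero if $\phi$ is nilpotent. Thus $H^i(\oX;j_!M)$ is the kernel of $\phi-1$ on $H^i(\oX;\Vh(-D))$. For $i<d$ and large $n$, the map $\phi^n$ factors through $H^i(\oX;\Vh(-p^nD))$, which vanishes by Serre duality and ampleness. So only $i=d$ contributes. By Serre duality and (\ref{dual}),
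$$h^d(\oX;j_!M)\le\dim_kH^0(\oX;\Vh(M^\vee)\otimes L),\qquad L=\omega_{\oX}(2D).$$

Fix a closed point $x\in X$, a very ample class $A$ and an integer $N\ge\max(0,L\cdot A^{d-1})$. Suppose that a section of $\Vh(M^\vee)\otimes L$ vanishes to order $>N$ at $x$. Its coordinates with respect to a basis of $M^\vee$ are sections of $q^*L$ which vanish to order $>N$ at all $|\Delta|$ points over $x$. The norm of a nonzero coordinate would define an effective divisor on $\oX$ of degree at most $N|\Delta|$ with multiplicity greater than $N|\Delta|$ at $x$. This is impossible. So a section is determined by its $N$-jet at $x$, and $h^d(\oX;j_!M)\le\binom{N+d}{d}r$.
\end{proof}

\subsection{The finiteness theorem}
We use de Jong's theorem \cite[Theorem 7.3]{dJ} in the following form. For an integral variety $X$ there are a good compactification $X'\subset\oX'$, a finite group $G$ acting on $\oX'$ and preserving $X'$, and a $G$-invariant alteration $X'\to X$ such that $k(X')^G$ is purely inseparable over $k(X)$. There is no control over the order of $G$ or over its stabilizers.

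\begin{theorem}\label{linear}
Let $X$ be a variety of dimension $d$. There is a constant $C$ such that
$$h^i_t(X;M)\le C\rk M$$
for all $i$, all primes $\ell$ including $p$, and all tame coefficient systems $M$ over $\F_\ell$. Moreover, $H^i_t(X;M)=0$ for $i>2d$, and for $i>d$ if $\ell=p$.
\end{theorem}
\begin{proof}
First let $\ell\ne p$. By (\ref{ell}) we may use \'etale cohomology, which vanishes above degree $2d$. By de Jong's theorem there is a proper hypercovering $X_\bullet\to X$ such that every component of every $X_a$ has a good compactification. The pullbacks of $M$ are tame. The bound follows from Proposition \ref{goodell} and the descent spectral sequence $H^b(X_a;M)\Rightarrow H^{a+b}(X;M)$, since only finitely many $a$ contribute in degrees $\le 2d$.

Now let $\ell=p$. We argue by induction on $d$, in four steps.

\emph{Step 1: reduction to a quotient.} Consider $X_1\to X$, $Z$ and $Z_1$ as in Lemma \ref{blowup}. Apply that lemma after base change to a tame torsor trivializing $M$. Proposition \ref{comparison} and (\ref{hs}) then give exact sequences
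$$H^{i-1}_t(Z_1;M)\to H_t^i(X;M)\to H^i_t(X_1;M)\oplus H^i_t(Z;M).$$
So if $Z$ and $Z_1$ have dimension $<d$, we may replace $X$ by $X_1$. We may also replace $X$ by its source under a finite universal homeomorphism. Thus we may assume that $X$ is normal and integral.

Choose $X'\subset\oX'$ and $G$ as in de Jong's theorem. The map $X'/G\to X$ is a modification of the normalization of $X$ in $k(X')^G$, followed by a finite universal homeomorphism. So we may assume $X=X'/G$.

Let $Y\to X$ be a tame $\Delta$-torsor trivializing $M$. Put $Y'=Y\times_XX'$ and let $\oY'$ be the normalization of $\oX'$ in $Y'$. The group $\Delta\times G$ acts on $\oY'$, and $Y'/G=Y$. By (\ref{hs}) and Theorem \ref{acyclic}, for every subgroup $P\subset G$ we have
\begin{equation}\label{borel}
\RG_t(X'/P,M)=\RG\big(\Delta,\RG(\oY'/P,\Fp)\otimes M\big).
\end{equation}

\emph{Step 2: reduction to a $p$-group.} Let $P$ be a Sylow $p$-subgroup of $G$. The transfer in the proof of Lemma \ref{smith} makes $\RG(\oY'/G,\Fp)$ a $\Delta$-equivariant direct summand of $\RG(\oY'/P,\Fp)$. By (\ref{borel}) we may therefore assume $G=P$. Put $\oX=\oX'/P$ and $\oY=\oY'/P$, so that $\oY/\Delta=\oX$.

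\emph{Step 3: the stabilizers of $\Delta$ on $\oY$ have order prime to $p$.} Otherwise a subgroup $Q\subset\Delta$ of order $p$ fixes a closed point of $\oY$. The torsor $Y\to Y/Q$ is tame. So (\ref{hs}) and Theorem \ref{acyclic} give
$$\RG_t(Y/Q,\Fp)=\RG\big(Q,\RG(\oY,\Fp)\big).$$
The fixed point splits off $\RG(Q,\Fp)$ from the right side, which therefore has cohomology in every degree $\geq 0$. The left side has no cohomology above degree $d$ by Proposition \ref{comparison}. This is a contradiction.

\emph{Step 4: the bound.} Let $q:\oY\to\oX$ be the quotient map and put $\Mh=(q_*\Fp\otimes M)^\Delta$. At the image of a geometric point $y$ of $\oY$, the complex $\RG(\Delta,q_*\Fp\otimes M)$ has stalk $\RG(\Delta_y,M)$. By Step 3 this equals $M^{\Delta_y}$. So (\ref{borel}) becomes
$$\RG_t(X,M)=\RG(\oX,\Mh).$$
In particular the cohomology vanishes above degree $d$.

Let $j:X'\to\oX'$ be the inclusion. We claim that the pullback of $\Mh$ to $\oX'$ is $j_*M$. Let $y'$ be a geometric point of $\oY'$ over $y$. At the image of $y'$, the natural map from this pullback to $j_*M$ is the inclusion $M^{\Delta_y}\subset M^{\Delta_{y'}}$. If $\gamma\in\Delta_y$, then $\gamma y'=gy'$ for some $g\in P$. Since $\Delta$ and $P$ commute, $\gamma^{|P|}$ fixes $y'$. The order of $\gamma$ is prime to $p$, so $\gamma$ fixes $y'$. Hence $\Delta_y=\Delta_{y'}$, which proves the claim.

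Lemma \ref{smith}, applied to the constant system $\oX'$ with $|P|=p^m$, now gives
$$\sum_ih^i_t(X;M)=\sum_ih^i(\oX'/P;\Mh)\le(d+1)^m\sum_ih^i(\oX';j_*M).$$
The variety $\oX'$ and the group $P$ do not depend on $M$. So Proposition \ref{goodp} completes the proof.
\end{proof}

\begin{theorem}\label{main}
Let $X$ be a separated scheme of finite type and dimension $d$ over an algebraically closed field of characteristic $p>0$. Then $\hT X$ is a retract in $\hHh$ of a finite profinite complex of dimension at most $\max(2d,2)$. If $X$ is connected, then $\hT X$ is weakly equivalent to a finite profinite complex if and only if $\chi(\hT X;M)/\rk M$ has the same value for all nonzero tame coefficient systems $M$.
\end{theorem}
\begin{proof}
We may assume that $X$ is connected. We check the conditions of Theorem \ref{criterion}. Conditions (2) and (3) are Theorem \ref{linear}.

Condition (1) is known, and we recall the argument. Choose a proper surjection $X_0\to X$ such that each component of $X_0$ has a good compactification. By descent \cite[IX 4.12 and 5.1]{SGA1}, the profinite \'etale fundamental group of $X$ is generated by the images of the fundamental groups of the components of $X_0$ and by finitely many further elements. In $\pi_1^t(X)$ these images are quotients of the tame fundamental groups of the components. Those groups are finitely generated by \cite[Theorem 1.1]{ESS}.
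\end{proof}

\begin{cor}
For every connected variety $X$ over $k$, the group $\pi_1^t(X)$ is finitely presented. The groups $H^i_t(X;M)$ are finite for every finite locally constant abelian sheaf $M$ on the tame site.
\end{cor}
\begin{proof}
The first assertion is part of Theorem \ref{criterion}. The second follows from Theorem \ref{linear} by filtering $M$.
\end{proof}

\begin{cor}
For every proper variety $X$ over $k$, the profinite \'etale homotopy type $\hEt X$ is finitely dominated. If $X$ is smooth, projective and connected, then $\hEt X$ is weakly equivalent to a finite profinite complex if and only if $\chi(X;M)=\chi(X)\cdot\rk M$ for every local system $M$ over $\Fp$.
\end{cor}
\begin{proof}
We have $\hEt X\simeq\hT X$. For smooth projective $X$, the formula for $\chi$ holds over all $\F_\ell$ with $\ell\neq p$ by Proposition \ref{goodell}.
\end{proof}

\begin{cor}
Let $X$ be a connected variety with finite tame fundamental group $\pi$. Then every profinite homotopy group $\pi_n^t(X)$ is topologically finitely generated.
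\end{cor}
\begin{proof}
Say that a profinite space $Y$ is \emph{uniform} if, for each $i$, the numbers $h^i(Y;\F_\ell)$ are bounded independently of the prime $\ell$. The universal covering of $\hT X$ is uniform, by Theorem \ref{linear} applied to $\F_\ell[\pi]$.

Let $Y$ be uniform and $(n-1)$-connected with $n\ge2$. Since $\Hom(\pi_nY,\F_\ell)=H^n(Y;\F_\ell)$, Lemma \ref{generators} shows that $\pi_nY$ is finitely generated. By Cartan's computation of the cohomology of Eilenberg--MacLane spaces \cite{Car}, the space $K(\pi_nY,n-1)$ is uniform. It is the fibre of the $n$-connected covering of $Y$, so this covering is uniform by the Serre spectral sequence. The assertion follows by induction on $n$.
\end{proof}

\subsection{Example: smooth curves}
We finally show that the retract in Theorem \ref{main} cannot be omitted. Let $X$ be the complement of $n$ points in a smooth connected projective curve of genus $g$ and $p$-rank $\sigma\le g$. By Theorem \ref{acyclic} and (\ref{ell}),
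$$\chi(\hT X;\Fp)=1-\sigma,\qquad\chi(\hT X;\F_\ell)=2-2g-n\quad(\ell\ne p).$$
These numbers agree only if $X=\A^1$ or $X$ is an ordinary elliptic curve.

In the first case $\hT X$ is a point. In the second case $\hT X=K(\pi,1)$ with $\pi=\Z_p\times\prod_{\ell\ne p}\Z_\ell^2$. Every Sylow subgroup of $\pi$ has a direct factor $\Z_\ell$ or $\Z_p$, so $\chi(\hT X;M)=0$ for every coefficient system $M$. Hence $\hT X$ is a finite profinite complex by Theorem \ref{main}. For every other smooth connected curve, $\hT X$ is finitely dominated but not weakly equivalent to a finite profinite complex.

\end{document}
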